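# Sums of four squares of primes, and of a prime and two squares of primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large $n\equiv4\pmod{24}$ is a sum of four squares of primes, and that every sufficiently large odd $n\not\equiv2\pmod 3$ is the sum of a prime and two squares of primes. Both results are unconditional. The main step shows that almost all locally admissible sums of two squares with a suitable highly composite divisor are sums of two squares of primes.

## 1. Introduction

Two conjectures going back to the work of Hua [Hu] in 1938 assert that the equations
$$n=p_1^2+p_2^2+p_3^2+p_4^2\qquad(n\equiv4 \bmod 24),\tag{1}$$
$$n=p_1+p_2^2+p_3^2\qquad(n\equiv1,3 \bmod 6)\tag{2}$$
are soluble in primes for all large $n$ in the stated classes. Hua proved the analogue of (1) with five squares. The best previous results on (1) and (2) are of three kinds.

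* **Exceptional sets.** The number of $n\le N$ for which (1) fails is $O(N^{11/32})$, by Kumchev and Zhao [KZ]. For (2) it is $O(N^{1/3+\varepsilon})$, by Zhao [Zh].
* **Short intervals.** Under the Riemann Hypothesis, Languasco and Zaccagnini [LZ] showed that every interval $[N,N+C(\log N)^4]$ contains an integer $p_1+p_2^2+p_3^2$.
* **Almost primes.** Greaves [Gr] solved (1) with two primes and two unrestricted integers. After Brüdern–Fouvry [BF] and Heath-Brown–Tolev [HT], Tsang and Zhao [TZ] solved it with one prime and three integers having at most five prime factors each. Very recently Sun [Su] solved it with two primes and two almost primes. Blomer, Grimmelt, Li and Rydin Myerson [BGLM] solved (2) with $p_2,p_3$ replaced by almost primes.

We prove both conjectures. Below, $C$ is an absolute constant.

**Theorem 1.** *Every sufficiently large $n\equiv4\pmod{24}$ is a sum of four squares of primes. The number of representations is at least $n(\log n)^{-C}$.*

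**Theorem 2.** *Every sufficiently large odd $n\not\equiv2\pmod3$ is the sum of a prime and two squares of primes. The number of representations is at least $n(\log n)^{-C}$.*

In particular, the interval in [LZ] may be replaced by $[N,N+4]$, with no hypothesis. The same proof gives the following.

**Theorem 3.** *Let $h$ be odd with $h\not\equiv1\pmod 3$. For large $N$, at least $N(\log N)^{-C}$ primes up to $N$ have the form $p_1^2+p_2^2+h$. For example, there are infinitely many primes $p_1^2+p_2^2-1$.*

**Corollary 4.** *Every sufficiently large integer is a sum of at most eight squares of primes, and eight cannot be replaced by seven.*

We do not obtain asymptotic formulae. The thresholds are ineffective, because Siegel's theorem is used.

### The method

Let $d$ be a product of $J\asymp\log\log N$ primes congruent to $1$ modulo $4$. An integer $m=d|w|^2\le N$, with $w\in\mathbb Z[i]$, has $2^J$ representations $m=|\alpha w|^2$, one for each of $2^J$ Gaussian integers $\alpha$ of norm $d$. If $2^J$ is a large power of $\log N$, one expects many of the points $\alpha w$ to have two prime coordinates.

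We prove this for almost all admissible $w$ by a second moment argument. The second moment counts prime values of four linear forms in two variables. This is a system of finite complexity in the sense of Green and Tao [GT]. Its coefficients exceed every power of $\log N$, but Leng's bound [Le] for the $U^3$ norm of the primes is strong enough to absorb them. It also lets us confine $m$ to a residue class modulo a second integer $a$ of similar size. We can therefore treat both summands of $n=m+m'$ at once, where $d\mid m$ and $a\mid m'$. The half-dimensional sieve supplies enough such decompositions.

Several ingredients have precedents. Erdős [Er] used highly composite divisors to find integers with many representations as $p_1^2+p_2^2$. Sabuncu [Sa] related the moments of this representation function to linear equations in primes. Sun [Su] uses the same family $\{\alpha w\}$, a second moment and the half-dimensional sieve to obtain almost prime coordinates in one pair of variables. Our treatment of Siegel zeros follows Tao and Teräväinen [TT], and Section 6 adapts an argument of Iwaniec [Iw]. The main new ingredient is Proposition A below.

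## 2. Notation and quoted results

The letters $p,\ell$ denote primes, $\tau$ is the divisor function, and $\mathbb E$ denotes the average over a finite set. Throughout, $N$ is large and
$$L=\log N,\qquad X=\lceil\sqrt{2N}\,\rceil,\qquad Q=\exp\big((\log X)^{1/10}\big).$$
Implied constants are absolute unless indicated otherwise.

### Gowers uniformity

For $t>2$ and $n\in\mathbb Z$ put
$$\Lambda_t(n)=\prod_{\ell<t}\frac{\ell}{\ell-1}1_{\ell\nmid n}.$$
Following [TT, Definition 2.1], a *Siegel zero* is a zero $\beta\in(1-c_0/\log Q,1)$ of the $L$-function of a primitive real character $\chi$ of conductor $q_*<Q$. Here $c_0$ is a small absolute constant, and there is at most one such zero. If it exists, put
$$v(n)=\chi(|n|)\,|n|^{\beta-1}\quad(n\ne0),\qquad v(0)=0,\qquad \widetilde\Lambda=\Lambda_Q\cdot(1-v).$$
Siegel's theorem then gives $q_*\gg_A L^A$ for every $A$. If there is no Siegel zero, put $\widetilde\Lambda=\Lambda_Q$ and $q_*=1$.

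Fix a prime $P\in(10X,20X]$, and regard functions supported on $[-X,X]$ as functions on $\mathbb F_P$. Write $\|\cdot\|_{U^3}$ for the normalized Gowers norm on $\mathbb F_P$.

**Leng's theorem** ([Le, Theorem 2]; see also [MTW, Proposition 4.6]). *For some absolute $c>0$,*
$$\|(\Lambda-\widetilde\Lambda)1_{[1,X]}\|_{U^3}\ll\exp(-(\log X)^c).$$

Let $\vartheta(n)=\log|n|$ if $|n|$ is prime, and $\vartheta(n)=0$ otherwise. Proper prime powers contribute $O(LX^{-1/16})$ to the norm above, and $\vartheta,\widetilde\Lambda$ are even. So we may fix an absolute $\varepsilon\in(0,1/50)$ such that
$$\|(\vartheta-\widetilde\Lambda)1_{[-X,X]}\|_{U^3}\ll\exp(-L^{4\varepsilon}).\tag{3}$$

We also use the generalized von Neumann inequality. If $\psi_1,\dots,\psi_4$ are pairwise independent linear forms on $\mathbb F_P^2$, then
$$\Big|\mathbb E_{w\in\mathbb F_P^2}\prod_{k=1}^4f_k(\psi_k(w))\Big|\le\|f_1\|_{U^3}\prod_{k=2}^4\|f_k\|_\infty,\tag{4}$$
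and likewise with the indices permuted. To see this, choose $u_k\in\ker\psi_k$ with $\psi_1(u_k)=1$ for $k=2,3,4$. Replace $w$ by $w+h_2u_2+h_3u_3+h_4u_4$ and average over the $h_k$. The factor $f_k$ is independent of $h_k$, and three applications of Cauchy–Schwarz give (4).

### Sieves

Let $\Pi$ be a set of primes in $[7,t)$. In a finite set with nonnegative weights, suppose some elements are declared bad for $\ell$, for each $\ell\in\Pi$. For squarefree $e$ composed of primes in $\Pi$, write the weight of the elements bad for every $\ell\mid e$ as $Yg(e)+r_e$, with $g$ multiplicative. Let $S$ be the weight of the elements bad for no $\ell$, and let $V=\prod_{\ell\in\Pi}(1-g(\ell))$.

**(S1) Fundamental lemma** [FI, Theorem 6.9]. If $0\le g(\ell)\le4/(\ell-1)$, then for $s\ge s_0$,
$$S=YV\big(1+O(\exp(-s))\big)+O\Big(\sum_{e\le t^s}|r_e|\Big).$$
We fix the absolute constant $s_0$ so large that the factor $1+O(\exp(-s))$ is at least $1/2$.

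**(S2) Half-dimensional sieve** [FI, Theorem 11.13 and Chapter 14]. Suppose that every $\ell\in\Pi$ is $3\bmod4$ and $g(\ell)=1/(\ell-1)$. Then for $1\le s\le2$,
$$S\ge YV\big(c_1\sqrt{s-1}-o(1)\big)-\sum_{e\le t^s}|r_e|$$
as $t\to\infty$, uniformly in $\Pi$. Here $c_1>0$ is absolute.

**(S3) Prime pairs** [HR, Theorem 2.3]. Suppose that $(u_1,u_2)=1$ and $E=|u_1u_2(u_1v_2-u_2v_1)|\neq0$. In any interval of length $T\ge2$, the number of integers $t$ with $u_1t+v_1$ and $u_2t+v_2$ both prime is
$$\ll \frac E{\varphi(E)}\,\frac T{(\log T)^2}.$$

We also use the Bombieri–Vinogradov theorem, Weil's bound for character sums, and the Siegel–Walfisz theorem for $\mathbb Z[i]$ [Mi]. The last gives
$$\sum_{|\pi|^2\le t}\eta(\pi)\ll_A t(\log t)^{-2}\tag{5}$$
for every nontrivial character $\eta$ of $(\mathbb Z[i]/q)^\times$ with $q\le(\log t)^A$. The sum is over all prime elements of $\mathbb Z[i]$.

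## 3. A random modulus and two propositions

Put
$$z=L^6,\qquad D=z^{s_0},\qquad y=\exp(L^{\varepsilon}),\qquad G=\exp(L^{3\varepsilon}).$$
Let $J$ be the least integer with
$$(3/4)^J\le D^{-3}L^{-9}.\tag{6}$$
Thus $J\asymp\log L$ and $D<y<G<Q$.

Fix an integer $b$ with $0<|b|\le N$. Let $\mathcal P$ be the set of primes $p\equiv1\pmod4$ with $y<p\le\exp(L^{2\varepsilon})$ and $p\nmid bq_*$. Then
$$H:=\sum_{p\in\mathcal P}\frac1p\sim\frac\varepsilon2\log L.$$
Let $\mathcal D$ be the set of squarefree $a\le G$ with all prime factors in $\mathcal P$, including $a=1$. Every $a\in\mathcal D$ satisfies $\varphi(a)\asymp a$.

Define a random Gaussian prime $\pi$ by choosing $p\in\mathcal P$ with probability $1/(Hp)$, and then choosing uniformly one of the eight Gaussian integers of norm $p$. Let $\pi_1,\dots,\pi_J$ be independent copies of $\pi$, and set
$$d=|\pi_1\cdots\pi_J|^2\le G.$$
We write $\mathbf P,\mathbf E$ for probability and expectation in this model. *With high probability* means with probability $1-o(1)$ as $N\to\infty$, uniformly in all other parameters.

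For each $a\in\mathcal D$, the product $ad$ is squarefree with probability $1-O(L^2/y)$. Also, for every $d_0$,
$$\mathbf P(d=d_0)\le\frac{J!}{H^Jd_0}\le\frac{L^{C_0}}{d_0}\tag{7}$$
with $C_0$ absolute, because $J/H\ll1$.

Call a positive integer $m$ **admissible** if

* $m\equiv2\pmod{24}$,
* $m\not\equiv\pm1\pmod5$, and
* $m$ has no prime factor congruent to $3$ modulo $4$.

Let $\mathcal E(a,d)$ be the set of admissible $m\le N$ with $d\mid m$ and $m\equiv b\pmod a$ that are **not** sums of two squares of primes.

**Proposition A.** *Let $a\in\mathcal D$. With high probability,*
$$|\mathcal E(a,d)|\le\frac N{adL^3}.$$

**Proposition B.** *Let $a\in\mathcal D$, $\lambda\in\{1,-1,-2\}$ and $x=N/(4a)$. Suppose that $1\le b+\lambda at\le N$ for $x/2<t\le x$. Let $r$ be coprime to $120$, with*
$$b+\lambda r\equiv2\pmod{24},\qquad b+\lambda r\not\equiv\pm1\pmod5.$$
*With high probability, there are $\gg N/(adL^{3/2})$ primes $p\in(x/2,x]$ with $ap\equiv r\pmod{120}$ for which $b+\lambda ap$ is admissible and divisible by $d$.*

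## 4. Deduction of the main results

**Proof of Theorem 1.** Take $N=b=n$ and $\lambda=-2$. The numbers $n-2$ and $n+2$ cannot both be $\pm1$ modulo $5$. So we can choose $r$ with
$$r\equiv1\pmod{24},\qquad r\equiv\pm1\pmod5,\qquad n-2r\not\equiv\pm1\pmod5.$$

Let $a$ and $d$ be independent copies of the random modulus. With high probability both lie in $\mathcal D$. Condition on $a$ and apply Propositions A and B. Then condition on $d$ and apply Proposition A with the roles of $a$ and $d$ exchanged. It follows that, with high probability, the conclusion of Proposition B holds and
$$|\mathcal E(a,d)|+|\mathcal E(d,a)|\le\frac{2N}{adL^3}.$$
Call such a pair $(a,d)$ good.

Fix a good pair. For each prime $p$ supplied by Proposition B, put
$$m=n-2ap,\qquad m'=2ap.$$
Then $m$ is admissible, $d\mid m$, and $m\equiv n\pmod a$. Since $ap\equiv r\pmod{120}$ and $a\equiv 1\pmod 4$, we have
$$p\equiv1\pmod4,\qquad m'\equiv2\pmod{24},\qquad m'\equiv\pm2\pmod5.$$
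So $m'$ is also admissible. It satisfies $a\mid m'$ and $m'\equiv n\pmod d$.

There are $\gg N/(adL^{3/2})$ such primes $p$. At most $2N/(adL^3)$ of them have $m\in\mathcal E(a,d)$ or $m'\in\mathcal E(d,a)$. For all the others, both $m$ and $m'$ are sums of two squares of primes. Hence $n=m+m'$ is a sum of four squares of primes.

To count representations, let $\mathcal T$ be the set of $m$ such that $m$ and $n-m$ are both sums of two squares of primes. By (7),
$$\sum_{m\in\mathcal T}\tau(m)\tau(n-m)\gg\sum_{(a,d)\text{ good}}\frac N{adL^{3/2}}\gg NL^{-2C_0-3/2}.$$
On the other hand,
$$\sum_{m<n}\tau(m)^2\tau(n-m)^2\le\sum_{m\le N}\tau(m)^4\ll NL^{15}.$$
Cauchy–Schwarz gives $|\mathcal T|\gg NL^{-4C_0-18}$. ∎

**Proof of Theorems 2 and 3.** Take $a=1$ and make the following choices.

* For Theorem 2, take $N=b=n$ and $\lambda=-1$. Choose $r\equiv n-2\pmod{24}$ with $r\not\equiv0,n\pm1\pmod5$.
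* For Theorem 3, take $b=-h$ and $\lambda=1$. Choose $r\equiv h+2\pmod{24}$ with $r\not\equiv0,h\pm1\pmod5$.

The hypotheses on $n$ and $h$ ensure that $(r,120)=1$. By the two propositions, with high probability there are $\gg N/(dL^{3/2})$ primes $p\le N$ for which $m=b+\lambda p$ is a multiple of $d$ and a sum of two squares of primes. Summing over $d$ and using (7) and Cauchy–Schwarz as above gives $\gg NL^{-2C_0-6}$ distinct values of $m$. ∎

**Proof of Corollary 4.** Each of $0,1,\dots,23$ is a sum of at most four terms from $\{1,4,9\}$. Hence sums of at most four terms from $\{25,4,9\}$ cover all classes modulo $24$. Theorem 1 now shows that eight squares suffice.

Next let $n\equiv96\pmod{120}$ be a sum of at most seven squares of primes. Suppose $u$ of the primes equal $2$, $v$ equal $3$, and $s$ are at least $5$. Then $s+4u+9v\equiv0\pmod{24}$.

If $s\ge3$, this forces $(s,u,v)=(3,3,1)$. Then $n-21\equiv0\pmod5$ is a sum of three squares of primes, so one of these primes is $5$. Thus in every case $n$ is a sum of two squares plus a bounded integer. Such $n$ have density zero, so seven squares do not suffice. ∎

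## 5. Proof of Proposition A

### 5.1. Set-up

We work on the event that $ad$ is squarefree. For $\sigma\subseteq\{1,\dots,J\}$ put
$$\alpha_\sigma=\prod_{j\notin\sigma}\pi_j\prod_{j\in\sigma}\bar\pi_j,$$
so that $|\alpha_\sigma|^2=d$. Let $K_0$ be the square $|\Re w|,|\Im w|\le\sqrt{N/d}$, and let
$$\mathcal W=\{w\in\mathbb Z[i]\cap K_0:\ d|w|^2\equiv b\pmod a\}.$$
Each prime factor of $a$ is $1\bmod4$ and does not divide $bd$. The congruence therefore has $\varphi(a)$ solutions modulo $a$, and
$$|\mathcal W|=\frac{4N\varphi(a)}{a^2d}+O(a\sqrt N)\asymp\frac N{ad}.\tag{8}$$

For $f:\mathbb Z\to\mathbb R$ define
$$R[f](w)=\mathbb E_\sigma\, f(\Re(\alpha_\sigma w))\,f(\Im(\alpha_\sigma w)).$$
For $w\in\mathcal W$ all the arguments lie in $[-X,X]$. If $R[\vartheta](w)>0$, then $d|w|^2$ is a sum of two squares of primes.

Write $\|F\|^2=\mathbb E_{w\in\mathcal W}|F(w)|^2$. We shall pass from $\vartheta$ to $\Lambda_z$ in this norm, by way of $\widetilde\Lambda$ and $\Lambda_Q$. We then bound $R[\Lambda_z]$ from below pointwise.

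For distinct subsets $\sigma,\rho$, consider the four linear forms in $(\Re w,\Im w)$
$$\psi_1=\Re(\alpha_\sigma w),\quad\psi_2=\Im(\alpha_\sigma w),\quad\psi_3=\Re(\alpha_\rho w),\quad\psi_4=\Im(\alpha_\rho w).$$
Each is nonzero modulo every prime, because $d$ is squarefree. Up to sign, the determinant of any two of them is $d$, $\Re(\alpha_\sigma\bar\alpha_\rho)$ or $\Im(\alpha_\sigma\bar\alpha_\rho)$. Put
$$\Delta=\Re(\alpha_\sigma\bar\alpha_\rho)\,\Im(\alpha_\sigma\bar\alpha_\rho).$$
If $j$ lies in exactly one of $\sigma,\rho$, then exactly one of $\pi_j,\bar\pi_j$ divides $\alpha_\sigma\bar\alpha_\rho$. So this number is neither real nor purely imaginary, and $0<|\Delta|\le d^2$. The four forms are pairwise independent modulo every prime not dividing $d\Delta$, and in particular modulo $P$.

Let $f,g\in\{\vartheta,\widetilde\Lambda,\Lambda_Q,\Lambda_z\}$. These functions are $O(L)$ on $[-X,X]$. Expanding the square, and using $2^{-J}\le L^{-9}$ for the terms with $\sigma=\rho$, we obtain
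$$\|R[f]-R[g]\|^2=4^{-J}\sum_{\sigma\ne\rho}\Gamma_{\sigma\rho}(f,g)+O(L^{-5}),\tag{9}$$
where
$$\Gamma_{\sigma\rho}(f,g)=\mathbb E_{w\in\mathcal W}\big(f(\psi_1)f(\psi_2)-g(\psi_1)g(\psi_2)\big)\big(f(\psi_3)f(\psi_4)-g(\psi_3)g(\psi_4)\big).$$

### 5.2. From the primes to the Siegel model

**Lemma 1.** $\|R[\vartheta]-R[\widetilde\Lambda]\|^2\ll L^{-4}$.

*Proof.* Let $\sigma\ne\rho$. By telescoping, $\Gamma_{\sigma\rho}(\vartheta,\widetilde\Lambda)$ is a sum of four averages $\mathbb E_{w\in\mathcal W}\prod_kf_k(\psi_k(w))$. In each, every $f_k$ is $O(L)$ and supported on $[-X,X]$, and at least one $f_k$ equals $(\vartheta-\widetilde\Lambda)1_{[-X,X]}$.

Embed $\mathcal W$ in $\mathbb F_P^2$. It is a disjoint union of $\varphi(a)$ products of two arithmetic progressions. Hence $1_{\mathcal W}$ is a linear combination of additive characters whose coefficients have total absolute value $O(aL^2)$.

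Since $\psi_1,\psi_2$ are independent modulo $P$, each character is the product of a character of $\psi_1(w)$ and a character of $\psi_2(w)$. We absorb these into $f_1$ and $f_2$, which changes neither their sup norms nor their $U^3$ norms. By (3), (4) and (8),
$$\Gamma_{\sigma\rho}(\vartheta,\widetilde\Lambda)\ll\frac{P^2}{|\mathcal W|}\,aL^5\exp(-L^{4\varepsilon})\ll G^3L^5\exp(-L^{4\varepsilon})\ll L^{-4}.$$
Now apply (9). ∎

### 5.3. Correlations of the models

Fix $\sigma\ne\rho$, parameters $t_1,\dots,t_4\in\{z,Q\}$, and a set $I\subseteq\{1,2,3,4\}$. If there is no Siegel zero, take $I=\emptyset$. Put
$$\Phi(w)=\prod_{k=1}^4\Lambda_{t_k}(\psi_k(w))\prod_{k\in I}\chi(\psi_k(w)).$$

The odd part of $q_*$ is squarefree and its $2$-part divides $8$. Write $\chi=\prod_\ell\chi_\ell$, where $\chi_\ell$ is the Legendre symbol for odd $\ell\mid q_*$, and is identically $1$ for $\ell\nmid q_*$. Then $\Phi=\prod_{\ell<Q}\Phi_\ell$, where
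$$\Phi_\ell(w)=\prod_{k:\ \ell<t_k}\frac{\ell}{\ell-1}1_{\ell\nmid\psi_k(w)}\prod_{k\in I}\chi_\ell(\psi_k(w)).$$
Let $\gamma_\ell$ be the mean of $\Phi_\ell$ over $w$ modulo $\ell$, or modulo $8$ if $\ell=2$. When $\ell\mid a$, the mean is taken only over the solutions of $d|w|^2\equiv b\pmod\ell$. We have
$$|\Phi_\ell|,\ |\gamma_\ell|\le(1-1/\ell)^{-4},\qquad\prod_{\ell<Q}(1-1/\ell)^{-4}\ll L.\tag{10}$$

**Lemma 2.** *For every convex set $K\subseteq K_0$,*
$$\mathbb E_{w\in\mathcal W}1_K(w)\Phi(w)=\frac{\operatorname{area}K}{\operatorname{area}K_0}\prod_{\ell<Q}\gamma_\ell+O(L^{-10}).$$

*Proof.* Let $M=\operatorname{lcm}(120,a,q_*)\le120Q^2$, and fix a class $w_0$ modulo $M$. For $\ell\mid M$, the function $\Phi_\ell$ is constant on this class.

For $\ell\nmid M$, it is a constant multiple of the indicator of the complement of a set $\Omega_\ell\subset\mathbb F_\ell^2$. This set is a union of at most four lines, so it has density $g(\ell)\le4/\ell$.

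Let $e$ be a squarefree product of primes $\ell<Q$ not dividing $M$. The number of $w\in K$ with $w\equiv w_0\pmod M$ and $w\in\Omega_\ell$ for all $\ell\mid e$ is
$$g(e)\frac{\operatorname{area}K}{M^2}+O(e^2\sqrt N).$$
Apply (S1) with $t=Q$ and $Q^s=N^{1/10}$, so that $s\gg L^{9/10}$. The remainders total $O(N^{4/5})$. With (10), this gives
$$\sum_{\substack{w\in K\\ w\equiv w_0\ (M)}}\Phi(w)=\frac{\operatorname{area}K}{M^2}\prod_{\ell\mid M}\Phi_\ell(w_0)\prod_{\substack{\ell<Q\\ \ell\nmid M}}\gamma_\ell+O\big(N\exp(-\sqrt L)\big).$$
Sum over the $M^2\varphi(a)/a^2$ classes with $d|w_0|^2\equiv b\pmod a$, using the Chinese remainder theorem. Dividing by (8) proves the lemma. ∎

**Lemma 3.** $\|R[\Lambda_Q]-R[\Lambda_z]\|^2\ll L^{-4}$.

*Proof.* Expand $\Gamma_{\sigma\rho}(\Lambda_Q,\Lambda_z)$ into four terms, two with each sign. Apply Lemma 2 to each, with $K=K_0$ and $I=\emptyset$. The product $\prod_{\ell<z}\gamma_\ell$ is the same in all four terms, and is $O((\log z)^4)$.

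Let $z\le\ell<Q$, and let $\nu$ be the number of $k$ with $t_k=Q$. If $\ell\nmid ad\Delta$, the four lines $\psi_k=0$ are distinct modulo $\ell$. Hence
$$\gamma_\ell=(1-1/\ell)^{-\nu}\big(1-\nu/\ell+O(\ell^{-2})\big)=1+O(\ell^{-2}).$$
For the $O(L)$ primes dividing $ad\Delta$, we still have $\gamma_\ell=1+O(1/\ell)$. When $\ell\mid a$, this holds because each line contains at most two of the $\ell-1$ points on the conic $d|w|^2=b$.

Thus $\prod_{z\le\ell<Q}\gamma_\ell=1+O(L/z)$ in each of the four terms. The main terms cancel, leaving
$$\Gamma_{\sigma\rho}(\Lambda_Q,\Lambda_z)\ll(\log z)^4L/z+L^{-10}\ll L^{-4}.$$
Now apply (9). ∎

### 5.4. Removing the Siegel zero

**Lemma 4.** *Let $q\ge L^{100}$ be squarefree. Let $F$ be an integral binary quartic form that is a nonzero polynomial modulo each prime factor of $q$. Then*
$$\mathbf P\big(q\mid F(\Re\pi,\Im\pi)\big)\ll L^{-49}.$$

*Proof.* Passing to a divisor, we may assume that $q$ is either a prime at least $L^{100}$ or an integer in $[L^{100},L^{200}]$. Modulo each prime factor of $q$, the zeros of $F$ lie on at most four lines.

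For $U\ge\sqrt y$, count the integer points in $[-U,U]^2$ with $q\mid F$. Their number is $O(U+U^2/q)$ in the first case, and $O(U^2\tau(q)^2/q)$ in the second. Both bounds are $O(U^2L^{-50})$.

The random prime $\pi$ takes each value $\xi$ with probability at most $|\xi|^{-2}$. Summing over $O(L)$ dyadic ranges of $|\xi|$ proves the lemma. ∎

**Lemma 5.** *With high probability, $\|R[\widetilde\Lambda]-R[\Lambda_Q]\|^2\le L^{-4}$.*

*Proof.* We may assume that the Siegel zero exists. Fix $\sigma\ne\rho$. Then $\Gamma_{\sigma\rho}(\widetilde\Lambda,\Lambda_Q)$ is a signed sum of nine terms
$$\mathbb E_{w\in\mathcal W}\prod_{k=1}^4\Lambda_Q(\psi_k(w))\prod_{k\in I}v(\psi_k(w)),\qquad I\ne\emptyset.\tag{11}$$
For $n\neq0$ we have
$$v(n)=\chi(n)\,\chi(\operatorname{sgn}n)\int_0^1 1_{|n|\le u^{-1/(1-\beta)}}\,du.$$
Insert this in (11), and split according to the signs of the $\psi_k(w)$. Once the signs and the integration variables are fixed, $w$ ranges over a convex set. By Lemma 2, the term (11) is therefore $O(\prod_{\ell<Q}|\gamma_\ell|+L^{-10})$.

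Let $q_0$ be the odd part of $q_*$, and let $q'=q_0/(q_0,\Delta)$. If $\ell\mid q'$, then $\ell\nmid ad\Delta$, so the $\psi_k$ are pairwise independent modulo $\ell$. Choose $k_1\in I$ and $k_2\neq k_1$, and use $\psi_{k_1},\psi_{k_2}$ as coordinates on $\mathbb F_\ell^2$.

For each fixed nonzero value of $\psi_{k_2}$, the product $\prod_{k\in I}\psi_k$ is a nonconstant squarefree polynomial in $\psi_{k_1}$ of degree at most four. The four lines $\psi_k=0$ have density $O(1/\ell)$. Weil's bound therefore gives $\gamma_\ell\ll\ell^{-1/2}$. Using (10) at the other primes, we obtain
$$\Gamma_{\sigma\rho}(\widetilde\Lambda,\Lambda_Q)\ll L(q')^{-1/3}+L^{-10}.\tag{12}$$

It remains to show that $q'$ is rarely small. Exchanging $\sigma$ and $\rho$ if necessary, choose $j\in\rho\setminus\sigma$, and condition on all the primes other than $\pi_j$. Then $\alpha_\sigma\bar\alpha_\rho=(\xi_1+i\xi_2)\pi_j^2$, where $\xi_1,\xi_2$ are fixed and $\xi_1^2+\xi_2^2$ is coprime to $q_0$. Writing $\pi_j=u_1+iu_2$, we have
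$$\Delta=\big(\xi_1(u_1^2-u_2^2)-2\xi_2u_1u_2\big)\big(\xi_2(u_1^2-u_2^2)+2\xi_1u_1u_2\big).$$
This quartic form is a nonzero polynomial modulo each prime factor of $q_0$.

If $q'<L^{18}$, then $q_0/e$ divides $\Delta$ for some divisor $e<L^{18}$ of $q_0$. Siegel's theorem gives $q_0/e\ge L^{100}$. By Lemma 4, this event has probability $O(L^{18-49})$.

Combining this with (9) and (12) gives
$$\mathbf E\Big[1_{ad\text{ squarefree}}\,\|R[\widetilde\Lambda]-R[\Lambda_Q]\|^2\Big]\ll L^{-5}.$$
Markov's inequality completes the proof. ∎

### 5.5. The small primes

Call $w\in\mathbb Z[i]$ *primitive* if no rational prime divides it.

**Lemma 6.** *With high probability, $R[\Lambda_z](w)\gg(\log L)^{-2}$ simultaneously for all primitive $w$ such that $d|w|^2$ is admissible.*

*Proof.* We first show that the $\alpha_\sigma$ are equidistributed to small moduli, by the random subset product argument of Erdős and Rényi [ER].

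For odd squarefree $q\le D$, let
$$T_q=\{t\in\mathbb Z[i]/q:\ t\bar t=1\}\cong\prod_{\ell\mid q}T_\ell.$$
Here $|T_\ell|=\ell-\left(\frac{-1}\ell\right)$. The homomorphism $\xi\mapsto\bar\xi/\xi$ from $(\mathbb Z[i]/q)^\times$ to $T_q$ has kernel $(\mathbb Z/q)^\times$. Comparing orders shows that it is onto.

Put
$$t_\sigma=\alpha_\sigma/\alpha_\emptyset=\prod_{j\in\sigma}\bar\pi_j/\pi_j\in T_q.$$
For a nontrivial character $\eta$ of $T_q$,
$$\mathbb E_\sigma\,\eta(t_\sigma)=\prod_{j=1}^J\frac{1+\eta(\bar\pi_j/\pi_j)}2.$$
The character $\xi\mapsto\eta(\bar\xi/\xi)$ is nontrivial. So (5) and partial summation give $\mathbf E\,\eta(\bar\pi/\pi)\ll1/H=o(1)$; the inert primes and the primes dividing $bq_*$ contribute negligibly. By independence,
$$\mathbf E\,|\mathbb E_\sigma\eta(t_\sigma)|^2=\big(\tfrac12+o(1)\big)^J\le(3/4)^{2J}.$$
There are at most $D^3$ pairs $(q,\eta)$. By (6), Cauchy–Schwarz and Markov's inequality, with high probability
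$$\sum_{q\le D}\ \sum_{\eta\ne1}|\mathbb E_\sigma\,\eta(t_\sigma)|\le L^{-1},\tag{13}$$
where $q$ runs over odd squarefree integers. Assume that (13) holds.

Let $w$ be primitive with $m=d|w|^2$ admissible. A prime $\ell<z$ does not divide $d$, so it cannot divide both coordinates of $\alpha_\sigma w$. If it divides one coordinate, then $m$ is a nonzero square modulo $\ell$. Admissibility rules this out for $\ell=2,3,5$.

For $7\le\ell<z$, let $\Omega_\ell$ be the set of $t\in T_\ell$ such that $t\alpha_\emptyset w$ has a zero coordinate modulo $\ell$. This set is empty if $\ell\mid m$. Otherwise $t\mapsto t\alpha_\emptyset w$ maps $T_\ell$ injectively into the conic $u_1^2+u_2^2=m$, which has at most four points on the axes. Hence
$$g(\ell):=|\Omega_\ell|/|T_\ell|\le4/(\ell-1).$$

Give each $\sigma$ weight $2^{-J}$, and call it bad for $\ell$ if $t_\sigma\in\Omega_\ell$. Take $Y=1$. For $e\le D$, expand the indicator of $\prod_{\ell\mid e}\Omega_\ell$ in characters of $T_e$. The constant coefficient is $g(e)$, and all others have modulus at most $1$. So (13) gives $\sum_{e\le D}|r_e|\le L^{-1}$.

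By (S1), the proportion of $\sigma$ for which neither coordinate of $\alpha_\sigma w$ has a prime factor below $z$ is at least
$$\frac12\prod_{7\le\ell<z}\Big(1-\frac4{\ell-1}\Big)-O(L^{-1})\gg(\log z)^{-4}.$$
For each such $\sigma$, the product of the two values of $\Lambda_z$ is $\asymp(\log z)^2$. The lemma follows. ∎

### 5.6. Completion of the proof

With high probability, Lemmas 1, 3, 5 and 6 all apply. The first three give
$$\|R[\vartheta]-R[\Lambda_z]\|^2\ll L^{-4}.$$

Let $m\in\mathcal E(a,d)$. Then $m/d$ is twice a product of primes congruent to $1$ modulo $4$. Choosing a single Gaussian prime above each distinct prime factor, we can write $m=d|w|^2$ with $w$ primitive. This $w$ lies in $\mathcal W$, and different $m$ give different $w$.

We have $R[\vartheta](w)=0$ by the definition of $\mathcal E(a,d)$, while $R[\Lambda_z](w)\gg(\log L)^{-2}$ by Lemma 6. Therefore
$$|\mathcal E(a,d)|\,(\log L)^{-4}\ll|\mathcal W|\,L^{-4}\ll\frac N{adL^4}.$$
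This proves Proposition A. ∎

## 6. Proof of Proposition B

Let $\delta\in(0,1/100)$ be an absolute constant, to be chosen at the end. We take $N$ large in terms of $\delta$, and put
$$D_1=N^{1/2-\delta},\qquad Z=N^{1/2-2\delta},\qquad\mathfrak S=\prod_{\substack{\ell\mid b\\ \ell\equiv3\ (4)}}\Big(1-\frac1\ell\Big)^{-1}\ge1.$$

**Level of distribution.** Let
$$E(q)=\max_{(u,q)=1}\Big|\#\{x/2<p\le x:\ p\equiv u\ (q)\}-\frac1{\varphi(q)}\int_{x/2}^x\frac{dt}{\log t}\Big|.$$
We have $x=N^{1-o(1)}$ and $G=N^{o(1)}$. The Bombieri–Vinogradov theorem, together with Cauchy–Schwarz and the trivial bound $E(q)\ll x/\varphi(q)$, gives
$$\sum_{q\le120GD_1}\tau(q)E(q)\ll_{A,\delta}xL^{-A}$$
for every $A$. By (7), the expectation of $d\sum_{e\le D_1}E(120de)$ is $O_\delta(xL^{-3})$. So, with high probability, $ad$ is squarefree and
$$\sum_{e\le D_1}E(120de)\le\frac x{dL^2}.\tag{14}$$
Fix such a $d$.

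**The lower bound sieve.** Let $\mathcal M$ be the set of integers $m=b+\lambda ap$ with
$$x/2<p\le x,\qquad p\nmid b,\qquad ap\equiv r\pmod{120},\qquad d\mid m.$$
The last two conditions place $p$ in a single reduced class modulo $120d$. The condition $p\nmid b$ excludes at most one prime.

Every $m\in\mathcal M$ satisfies $m\equiv2\pmod{24}$ and $m\not\equiv\pm1\pmod5$. Since $(ap,b)=1$, no odd prime factor of $m$ divides $ab$.

Let $\Pi$ be the set of primes $\ell\equiv3\pmod4$ with $7\le\ell<Z$ and $\ell\nmid b$. These primes do not divide $120ad$. For squarefree $e$ composed of them,
$$\#\{m\in\mathcal M:\ e\mid m\}=\frac Y{\varphi(e)}+O(E(120de)+1),$$
where
$$Y=\frac1{\varphi(120d)}\int_{x/2}^x\frac{dt}{\log t}\asymp\frac N{adL}.$$
Mertens' theorem in progressions gives $V\asymp\mathfrak SL^{-1/2}$. Also $s=\log D_1/\log Z$ lies in $[1+2\delta,2]$.

By (S2) and (14), the number of $m\in\mathcal M$ with no prime factor $\ell\equiv3\pmod4$ below $Z$ is at least
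$$c_2\,\delta^{1/2}\,\frac{\mathfrak SN}{adL^{3/2}},\tag{15}$$
where $c_2>0$ is independent of $\delta$.

**Removing the inadmissible survivors.** Suppose that $m$ is counted in (15) but is not admissible. Since $m/2\equiv1\pmod4$, it has an even number of prime factors congruent to $3$ modulo $4$, counted with multiplicity. Since $Z^4>N$, it has exactly two. Thus
$$m=2dk\ell_1\ell_2,\qquad Z\le\ell_1\le\sqrt N,\qquad k\le N^{4\delta},$$
where every prime factor of $k$ is $1\bmod4$ and does not divide $b$.

Fix a pair $k,\ell_1$ that occurs, and put $u=2dk\ell_1$. Then $(u,a)=1$ and $u\le N^{3/5}$. The integer solutions of $u\ell_2-\lambda ap=b$ have the form
$$p=p_0+\frac u{|\lambda|}t,\qquad \ell_2=\ell_0+\frac{\lambda}{|\lambda|}at\qquad(t\in\mathbb Z).$$
These two linear polynomials have coprime leading coefficients and determinant $b/|\lambda|$. The variable $t$ lies in an interval of length $N/(au)\ge N^{1/3}$. By (S3), the number of solutions in primes is
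$$\ll\frac N{\varphi(a)\varphi(u)L^2}\cdot\frac{|b|}{\varphi(|b|)}\ll\frac N{adL^2}\cdot\frac{|b|}{\varphi(|b|)}\cdot\frac1{\varphi(k)\ell_1}.$$

We now sum over $\ell_1$ and $k$. Mertens' theorem gives $\sum_{Z\le\ell_1\le\sqrt N}1/\ell_1\ll\delta$, and
$$\sum_k\frac1{\varphi(k)}\le\prod_{\substack{\ell\le N^{4\delta},\ \ell\nmid b\\ \ell\equiv1\ (4)}}\Big(1+\frac\ell{(\ell-1)^2}\Big)\ll(\delta L)^{1/2}\prod_{\substack{\ell\mid b\\ \ell\equiv1\ (4)}}\Big(1-\frac1\ell\Big).$$
Here the prime factors of $b$ above $N^{4\delta}$ affect the last product only by a factor $1+o(1)$.

The last product, multiplied by $|b|/\varphi(|b|)$, is at most $2\mathfrak S$. So the number of inadmissible survivors is at most
$$C_2\,\delta^{3/2}\,\frac{\mathfrak SN}{adL^{3/2}},\tag{16}$$
with $C_2$ independent of $\delta$.

Choose $\delta<c_2/(2C_2)$. Subtracting (16) from (15) leaves $\gg N/(adL^{3/2})$ admissible elements of $\mathcal M$. This proves Proposition B, and completes the proofs of Theorems 1–3. ∎

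## References

[BF] J. Brüdern and É. Fouvry, *Lagrange's four squares theorem with almost prime variables*, J. Reine Angew. Math. 454 (1994).

[BGLM] V. Blomer, L. Grimmelt, J. Li and S. L. Rydin Myerson, *Additive problems with almost prime squares*, arXiv:2111.01601.

[Er] P. Erdős, *On the sum and difference of squares of primes*, J. London Math. Soc. 12 (1937).

[ER] P. Erdős and A. Rényi, *Probabilistic methods in group theory*, J. Analyse Math. 14 (1965).

[FI] J. Friedlander and H. Iwaniec, *Opera de Cribro*, AMS Colloquium Publications 57, 2010.

[Gr] G. Greaves, *On the representation of a number in the form $x^2+y^2+p^2+q^2$ where $p,q$ are odd primes*, Acta Arith. 29 (1976).

[GT] B. Green and T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010).

[HR] H. Halberstam and H.-E. Richert, *Sieve Methods*, Academic Press, 1974.

[HT] D. R. Heath-Brown and D. I. Tolev, *Lagrange's four squares theorem with one prime and three almost-prime variables*, J. Reine Angew. Math. 558 (2003).

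[Hu] L. K. Hua, *Some results in the additive prime number theory*, Quart. J. Math. Oxford 9 (1938), 68–80.

[Iw] H. Iwaniec, *Primes of the type $\varphi(x,y)+A$ where $\varphi$ is a quadratic form*, Acta Arith. 21 (1972).

[KZ] A. Kumchev and L. Zhao, *On sums of four squares of primes*, arXiv:1503.01799.

[Le] J. Leng, *Improved quadratic Gowers uniformity for the Möbius function*, arXiv:2212.09635.

[LZ] A. Languasco and A. Zaccagnini, *Sum of one prime and two squares of primes in short intervals*, J. Number Theory 159 (2016).

[Mi] T. Mitsui, *Generalized prime number theorem*, Japan. J. Math. 26 (1956).

[MTW] L. Matthiesen, J. Teräväinen and M. Wang, *Quantitative asymptotics for polynomial patterns in the primes*, arXiv:2405.12190.

[Sa] C. Sabuncu, *On the moments of the number of representations as sums of two prime squares*, arXiv:2307.11547.

[Su] Y.-C. Sun, *Lagrange's four-square theorem with two prime and two almost prime variables*, arXiv:2612.17112.

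[TT] T. Tao and J. Teräväinen, *Quantitative bounds for Gowers uniformity of the Möbius and von Mangoldt functions*, arXiv:2107.02158.

[TZ] K.-M. Tsang and L. Zhao, *On Lagrange's four squares theorem with almost prime variables*, J. Reine Angew. Math. 726 (2017).

[Zh] L. Zhao, *The additive problem with one prime and two squares of primes*, J. Number Theory 135 (2014), 8–27.
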